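\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Od}{\mathbb{O}}
\newcommand{\s}[1]{\mathcal{#1}}
\newcommand{\res}{\upharpoonright}
\newcommand{\DOM}{\mathrm{DOM}_B}
\newcommand{\el}{^{\mathrm{el}}}

\title{The complexity of the Borel domino problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the finite tile sets which admit a Borel tiling of every free Borel $\Z^2$-action form a $\Sigma^1_2$-complete set. The same holds in every higher dimension. The proof transfers gadget reductions for the classical domino problem to the Borel setting. All of our tile sets admit both measurable and Baire measurable tilings, so these two properties together do not imply Borel solvability for local problems on grids. We also obtain tile sets with Borel tilings but no $\Delta^1_1$ tilings.
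\end{abstract}

\section{Introduction}

Given finitely many square tiles, and rules saying which may be placed side by side, when is there a Borel way to tile all the orbits of a free $\Z^2$-action at once? We phrase this as a constraint satisfaction problem. A \textbf{template} for $\Z^n$ is a finite structure $\s D=(D,R_1,\dots,R_n)$ with binary relations. A \textbf{solution} on a $\Z^n$-space $X$ is a map $f:X\to D$ with $R_i(f(x),f(x+e_i))$ for all $x$ and $i$. Here are three examples.
\begin{enumerate}
\item If each $R_i$ is inequality on a set of size $k$, the solutions are the proper $k$-colorings of the Schreier graph.
\item If $D$ is a set of Wang tiles and $R_1,R_2$ say that adjacent sides match, the solutions are tilings.
\item If $D$ is the set of allowed patterns of a large enough size for a subshift of finite type (SFT), and the $R_i$ say that patterns overlap correctly, the solutions correspond to equivariant maps into the subshift.
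\end{enumerate}
By the last example, templates, SFTs and locally checkable labeling problems can be translated into one another computably.

\begin{dfn}
A template is \textbf{Borel solvable} if it has a Borel solution on every free Borel $\Z^n$-space. We write $\DOM(n)$ for the set of Borel solvable templates, coded as a subset of $\N$.
\end{dfn}

The classical domino problem asks whether a template has a solution on $\Z^2$ itself. Berger showed that it is undecidable, and in fact it is $\Pi^0_1$-complete \cite{Berger, Robinson}. The continuous version is also understood. Let $F(2^{\Z^n})$ be the free part of the shift.

\begin{thm}[Gao--Jackson--Krohne--Seward \cite{GJKS}]
The set of templates with a continuous solution on $F(2^{\Z^2})$ is $\Sigma^0_1$-complete.
\end{thm}

In dimension one, Borel, measurable and Baire measurable solvability coincide and are decidable \cite{GRpaths}. Greb\'ik and Rozho\v n studied the corresponding classes in higher dimensions \cite{GRgrids}. There Berlow, Bernshteyn, Lyons and Weilacher found problems which are solvable measurably but not Baire measurably \cite{BBLW}. For free groups, Weilacher separated the finite Baire classes of solutions \cite{Weilacher}. To our knowledge the complexity of $\DOM(2)$ has remained open. Counting quantifiers gives the upper bound $\Sigma^1_2$.

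Much more is known when the template is fixed and the Borel instance varies. Todor\v cevi\'c and Vidny\'anszky proved that Borel 3-colorability is $\mathbf\Sigma^1_2$-complete \cite{TV}. Thornton extended this to all templates without a Taylor polymorphism \cite{Thornton}; see \cite{FSV, GV} for later results. His method is to take a classical hardness reduction made of local gadgets, arrange that it carries Borel solutions in both directions, and apply it to a hard Borel problem. Our reduction also uses local gadgets, but with the instance fixed and the template varying.

\subsection{Results and problems}

\begin{thm}[See Theorem \ref{thm:complete}]\label{thm:main}
For every $n\geq2$, the set $\DOM(n)$ is $\Sigma^1_2$-complete under computable many-one reductions.
\end{thm}

To state a sharper form we need one more definition.

\begin{dfn}
A template is \textbf{measurably solvable} if it has a $\mu$-measurable solution on every free Borel $\Z^n$-space, for every Borel probability measure $\mu$. It is \textbf{Baire solvable} if it has a Baire measurable solution on every such space, for every compatible Polish topology.
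\end{dfn}

\begin{thm}[See Theorems \ref{thm:yes} and \ref{thm:no}]\label{thm:sharp}
For every $\Sigma^1_2$ set $P\subseteq\N$ there is a computable sequence of templates $\s D_e$ for $\Z^2$ such that:
\begin{enumerate}
\item if $e\in P$, then $\s D_e$ is Borel solvable;
\item if $e\notin P$, then $\s D_e$ has no Borel solution on the dyadic odometer;
\item every $\s D_e$ is measurably solvable and Baire solvable.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:separation}
For every $n\geq 2$, some template for $\Z^n$ is measurably solvable and Baire solvable, but not Borel solvable.
\end{cor}

As in \cite{TV, Thornton}, maximal complexity also rules out effective solutions.

\begin{cor}\label{cor:effective}
For every $n\geq2$ and every $\Delta^1_2$ real $r$, some Borel solvable template has no $\Delta^1_1(r)$ solution on $F(2^{\Z^n})$.
\end{cor}

Our gadgets make heavy use of the orientation of the grid, so we ask the following.

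\begin{prb}
Does $\DOM(2)$ remain $\Sigma^1_2$-complete on templates where $R_1=R_2$ is the edge relation of a simple graph?
\end{prb}

\subsection{Acknowledgements}

Several ingredients are borrowed. The tiles in the appendix are a variant of Robinson's \cite{Robinson}. Section \ref{sec:local} is in the tradition of the simulation theorems of Mozes \cite{Mozes} and Durand, Romashchenko and Shen \cite{DRS}. Drawing an SFT on a distorted grid is a device of Gangloff and Sablik \cite{GS}. Borel distorted grids were constructed by Slutsky \cite{Slutsky}. Theorem \ref{thm:grid} adds an odometer factor to such a grid, and it chooses markers in the manner of Boykin and Jackson \cite{BJ}. The combination of the Galvin--Prikry theorem with domination of branches comes from \cite{TV}. The polynomial recursion in Section \ref{sec:yes}, and the coupling which defeats it, are modeled on Tsirelson's example of a non-standard filtration; see \cite{CL}.

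\subsection{Outline of paper}

Section \ref{sec:background} collects background. In Section \ref{sec:local} we build tiles which simulate a computable recursion driven by the digits of an odometer. Most actions have no odometer factor, so in Section \ref{sec:elastic} we let the tiles sit on a distorted grid, and we show that a suitable distortion always exists. In Section \ref{sec:yes} we choose the recursion and prove parts (1) and (3) of Theorem \ref{thm:sharp}. A solution is free to pick its own distortion, and so it has some control over the digits. Section \ref{sec:no} shows that this control is not enough, which gives part (2). Appendix \ref{app} constructs the basic tiles.

\subsection{Notation and conventions}

Actions are written additively, and configurations are shifted by $(y+g)(g')=y(g+g')$. Distances within an orbit of a free action are Euclidean. We write $A\subseteq^*B$ if $A\setminus B$ is finite, and $[B]^\N$ for the set of infinite subsets of $B$. To \textbf{add a layer} to an SFT $Y$ is to pass to an SFT contained in $Y\times\Sigma^{\Z^2}$, for a finite alphabet $\Sigma$.

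\section{Background}\label{sec:background}

We use the Kuratowski--Ulam theorem, the topological zero-one law, and the fact that measure and category quantifiers preserve Borel sets \cite[8.41, 8.47, 16.1, 17.25]{Kechris}. A Borel graph of degree at most $k$ has a Borel $(k+1)$-coloring and a Borel maximal independent set \cite{KST}. For every $\Sigma^1_2$ set $P\subseteq\N$ there are uniformly computable trees $T^e$ on $2\times\N$ such that
\begin{equation}\label{eq:normal}
e\in P\iff(\exists w\in2^\N)\ T^e_w\text{ has no infinite branch},
\end{equation}
where $T_w=\{r\in\N^{<\N}:(w\res|r|,r)\in T\}$; see \cite{Moschovakis}.

\begin{thm}[Seward--Tucker-Drob \cite{STD}]\label{thm:std}
Every free Borel $\Z^n$-space has a Borel equivariant map to $F(2^{\Z^n})$.
\end{thm}

Thus a template is Borel solvable exactly when it has a Borel solution on $F(2^{\Z^n})$. The next lemma is well known.

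\begin{lem}\label{lem:ramsey}
Let $B\subseteq\N$ be infinite. A Borel map $w:[B]^\N\to2^\N$ which is invariant under finite changes is constant on $[B']^\N$ for some infinite $B'\subseteq B$.
\end{lem}
\begin{proof}
The Galvin--Prikry theorem \cite[19.11]{Kechris} gives infinite sets $B\supseteq B_0\supseteq B_1\supseteq\cdots$ such that bit $i$ of $w$ is constant on $[B_i]^\N$. Take an infinite $B'\subseteq B$ with $B'\subseteq^*B_i$ for all $i$.
\end{proof}

\begin{dfn}
The \textbf{dyadic odometer} $\Od$ is the group of pairs of 2-adic integers, on which $\Z^2$ acts by translation. For $z=(\xi,\zeta)\in\Od$, let $z(l)=(\xi(l),\zeta(l))\in\{0,1\}^2$ be the pair of $l$th binary digits.

An \textbf{$l$-block} is a class of points which agree in all digits in positions $\geq l$. It is a $2^l\times2^l$ square inside one orbit, and its \textbf{parent} is the $(l+1)$-block containing it.

The point $z$ is \textbf{regular} if $\xi,\zeta\notin\Z$, that is, if both have infinitely many digits of each kind. We write $\Od^*$ for the invariant set of regular points.
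\end{dfn}

Any two points of a regular orbit lie in a common block. We write $v(\xi)$ for the position of the lowest 1 in $\xi$.

\section{Local constructions}\label{sec:local}

A gadget can be satisfiable on every orbit without being satisfiable in a Borel way. So we keep track of Borel lifts as the gadgets are built.

\begin{dfn}
A \textbf{base} is an SFT $Y$ with Borel equivariant maps $o:Y\to\Od$ and $\sigma:\Od^*\to Y$ such that $o\circ\sigma$ is the identity. It \textbf{displays} a function $\varphi$ on $\Od^*$ if the letter $y(0)$ determines $\varphi(o(y))$ whenever $o(y)$ is regular.
\end{dfn}

When $o(y)$ is regular, we identify the site $g$ of $y$ with the point $o(y)+g$ of $\Od^*$. The local rules of a new layer may then refer to any displayed function. For regular $z=(\xi,\zeta)$, let $\delta(z)$ be $v(\xi)-v(\zeta)$ truncated to $[-2,2]$, and let
\[\alpha(z)=\xi(v(\xi)+1),\qquad\beta(z)=\zeta(v(\zeta)+1).\]

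\begin{lem}\label{lem:base}
Some base displays $z(0)$, $\delta$, $\alpha$ and $\beta$.
\end{lem}

This is proved in Appendix \ref{app}.

\begin{lem}\label{lem:automaton}
Suppose a finite automaton reads $z(0),z(1),\dots$ and halts on every regular $z$, with output $\varphi(z)$. Then some base displays $\varphi$.
\end{lem}
\begin{proof}
Let $Q$ be the set of states, $q_0$ the initial state, and $\Sigma$ the set of outputs. For a digit $a$ and a map $\gamma:Q\to\Sigma$, define $\Phi(a,\gamma):Q\to\Sigma$ as follows. A halting state is sent to its output. Any other state is sent to $\gamma(q')$, where $q'$ is its successor on reading $a$. We will label each block $B$ of level $l\geq1$ by a map $\gamma_B:Q\to\Sigma$, subject to
\begin{equation}\label{eq:parent}
\gamma_B=\Phi(z(l),\gamma_{B'})\qquad\text{for $z\in B$ and $B'$ the parent of $B$.}
\end{equation}
Following the finite run on $z$ shows that any such labeling has $\varphi(z)=\Phi(z(0),\gamma_B)(q_0)$, where $B$ is the 1-block of $z$. There is also a Borel labeling: let $\gamma_B(q)$ be the output of the run from $q$ on $z(l),z(l+1),\dots$, with a fixed default value if that run does not halt.

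Start with the base from Lemma \ref{lem:base}. Give each site a row label and a column label in $\Sigma^Q$. Require that the row labels at $z$ and $z-e_1$ agree if $\delta(z)\leq0$, that the column labels at $z$ and $z-e_2$ agree if $\delta(z)\geq0$, and that the two labels at $z$ agree if $\delta(z)=0$. An $l$-block contains one row with $v(\zeta)=l-1$ and one column with $v(\xi)=l-1$. The rules say exactly that, within the block $B$, this row and column carry a single label $\gamma_B$.

Suppose $\delta(z)=1$, and put $l=v(\xi)$. The column label at $z$ is $\gamma_{B'}$ for the $(l+1)$-block $B'$ of $z$. The row labels at $z-e_1$ and $z$ belong to the children of $B'$ whose $l$th digits are $(0,\beta(z))$ and $(1,\beta(z))$. Every child of every block of level at least 2 arises in this way, so (\ref{eq:parent}) is a local rule. Finally, the label of a 1-block appears at its site with $z(0)=(1,1)$. So one more layer can record $\varphi(z)$.
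\end{proof}

\begin{dfn}
A \textbf{recursion} is a computable sequence of nonempty finite sets $V_k$, integers $\ell_k\geq1$, and maps $f_k:\Delta_k\times V_{k+1}\to V_k$, where $\Delta_k=(\{0,1\}^2)^{\ell_k}$.

Let $G\subseteq\prod_k\Delta_k$ be Borel and invariant under finite changes. A \textbf{Borel solution} of the recursion on $G$ is a sequence of Borel maps $a_k:G\to V_k$ such that $a_k(d)$ depends only on $(d_j)_{j\geq k}$ and $a_k(d)=f_k(d_k,a_{k+1}(d))$.
\end{dfn}

\begin{thm}\label{thm:simulation}
From a program for a recursion one can compute an SFT $Y$ with the following properties. There are a Borel equivariant map $o:Y\to\Od$ and natural numbers $s_k\leq t_k$ with $s_{k+1}\geq t_k+\ell_k+2(k+1)$ such that, writing
\[d_k(z)=(z(t_k),\dots,z(t_k+\ell_k-1)),\qquad d(z)=(d_k(z))_k,\]
the following hold.
\begin{enumerate}
\item There are Borel maps $a_k:Y\to V_k$ such that $a_k(y+g)=a_k(y)$ whenever $o(y)+g$ and $o(y)$ lie in the same $s_k$-block, and such that for regular $o(y)$,
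\[a_k(y)=f_k\big(d_k(o(y)),a_{k+1}(y)\big).\]
\item If the recursion has a Borel solution on $G$, there is a Borel equivariant map from $\{z\in\Od^*:d(z)\in G\}$ to $Y$.
\end{enumerate}
\end{thm}
\begin{proof}
We first store a word in each block, and then make the words run a Turing machine.

Say that a row or column has \emph{type} $(i,j)$ if the two lowest 1s of its coordinate are in positions $i<j$. By Lemma \ref{lem:automaton}, some base displays the following data at a site $z=(\xi,\zeta)$ whose row has type $(i,j)$ and whose column has type $(i',j')$:
\begin{itemize}
\item $i'-i$ and $j'-j$, truncated to $[-2,2]$;
\item whether $i'<j+2$, whether $i<j'+2$, whether $i=0$, and whether $i=j-1$;
\item the digit $z(j+2)$.
\end{itemize}
Add row and column labels from a finite alphabet. Require that the row labels at $z$ and $z-e_1$ agree if $i'<j+2$, that the column labels at $z$ and $z-e_2$ agree if $i<j'+2$, and that the two labels at $z$ agree if $(i,j)=(i',j')$. A $(j+2)$-block $B$ contains two rows and two columns of type $(i,j)$. The rules say exactly that, within $B$, these four lines carry a single letter $W(B)_i$. So every block $B$ of level $l\geq3$ carries a word $W(B)$ of length $l-2$.

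Each such block has sites with $(i',j')=(i+1,j)$ at which its adjacent letters $W(B)_i$ and $W(B)_{i+1}$ are visible. It also has sites with $(i',j')=(i,j+1)$ at which $W(B)_i$, the digit $z(l)$, and the letter $W(B')_i$ of its parent are visible. First and last letters are recognizable. So we can impose arbitrary constraints on end letters, on adjacent letters, and on the triples $(W(B)_i,z(l),W(B')_i)$.

These constraints suffice for the usual tableau of a nondeterministic multitape Turing machine $M$ which starts on blank tapes at time 3, and whose step at time $l$ may depend on the input digit $z(l)$. Explicitly, letter $i$ records the transition about to be made, together with the contents and head markers of tape cells $i-2,\dots,i+2$. The constraints then say that, for each site $z$, the words on the blocks containing $z$ describe an infinite run of $M$ on input $z$. This defines $Y$, once $M$ is chosen.

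The machine guesses $a_0\in V_0$ and then works in stages. At time $s_k$ it holds $k$ and an element $a_k\in V_k$. It guesses $d\in\Delta_k$ and $a_{k+1}\in V_{k+1}$, and gets stuck unless $a_k=f_k(d,a_{k+1})$. It erases $a_k$ and its scratch work, returns its heads to standard positions, and waits until time $t_k$. In the next $\ell_k$ steps it erases $d$ one digit at a time, and gets stuck if a digit differs from the current input. It then waits at least $2(k+1)$ steps and begins the next stage. At all other times it ignores the input.

The times $s_k$ and $t_k$ are set by a deterministic clock running in parallel on separate tapes. In stage $k$ the clock simulates the test for every triple $(a_k,d,a_{k+1})$ before it signals time $t_k$. So these times do not depend on the guesses or the input.

For (1), let $a_k(y)$ be the element held at time $s_k$ in the run at the site $o(y)$. If $o(y)$ is not regular, use a fixed default value.

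For (2), take at each $z$ the run whose guesses are $d_k(z)$ and $a_k(d(z))$. At a time $l\in[s_k,t_k]$ its word depends only on $(d_j(z))_{j\geq k}$. The same holds with $k=0$ before time $s_0$. At a time $l\in[t_k,s_{k+1})$ the word depends only on the unread part of $d_k(z)$ and on $(d_j(z))_{j>k}$. In every case it depends only on the $l$-block of $z$. So these words, together with the map $\sigma$ of the base, give the required map into $Y$.
\end{proof}

\section{Elastic tilings}\label{sec:elastic}

\begin{dfn}
A \textbf{grid} in a free $\Z^2$-orbit is a subset $L$ with two commuting permutations $u_1,u_2$ such that:
\begin{enumerate}
\item $|u_i(p)-p-100e_i|\leq3$ for all $p\in L$ and $i=1,2$;
\item every point of the orbit is within distance 80 of $L$, and distinct points of $L$ are more than 80 apart.
\end{enumerate}
For $g\in\Z^2$ we write $u^g=u_1^{g_1}u_2^{g_2}$.
\end{dfn}

\begin{lem}\label{lem:grid}
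Suppose $u_1,u_2$ are commuting permutations of $L$ satisfying (1). Then
\[95|g|\leq|u^g(p)-p|\leq105|g|,\]
and every $u$-orbit comes within distance 80 of every point. In particular, $\Z^2$ acts freely and transitively on a grid.
\end{lem}
\begin{proof}
We have $|u^g(p)-p-100g|\leq3(|g_1|+|g_2|)\leq5|g|$. Given a point $q$, let $p$ be a nearest point of a given $u$-orbit. One of the four steps $a=u_i^{\pm1}(p)-p$ satisfies $\langle q-p,a\rangle\geq(100/\sqrt2-3)|q-p|$. Minimality gives $2\langle q-p,a\rangle\leq|a|^2\leq103^2$. Hence $|q-p|<80$.
\end{proof}

\begin{dfn}
For an SFT $Y$, a configuration of the \textbf{elastic version} $Y\el$ is a grid $L\subseteq\Z^2$ with a labeling $\phi$ of $L$ such that $g\mapsto\phi(u^g(p))$ belongs to $Y$ for $p\in L$.
\end{dfn}

We record $\phi(p)$ and the two vectors $u_i(p)-p$ at each $p\in L$, and leave the other sites blank. All of the conditions are then local. So $Y\el$ is an SFT, computable from $Y$.

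\begin{thm}\label{thm:grid}
Every free Borel $\Z^2$-space $X$ has a Borel choice $(L,u_1,u_2)$ of a grid in each orbit, and a Borel map $\theta:L\to\Od^*$ with $\theta(u^g(p))=\theta(p)+g$.
\end{thm}
\begin{proof}
Regard each orbit as the lattice in an affine plane. Formally, we work in the suspension $X\times[0,1)^2$. Put $R_n=100^{n+3}$, so that $\sum_{m<n}R_m\leq R_n/99$.

Take Borel maximal $R_n$-separated subsets of $X$. Each can be partitioned into $K$ Borel sets $M_n^1,\dots,M_n^K$ which are $20R_n$-separated, with $K$ independent of $n$. On each orbit choose the least $i$ with $\liminf_n\operatorname{dist}(x,M_n^i)/R_n\leq1$. Such an $i$ exists and does not depend on the point $x$ of the orbit. Put $M_n=M_n^i$ on that orbit. Then:
\begin{itemize}
\item[$(*)$] each bounded subset of a plane lies within $2R_n$ of a single point of $M_n$, for infinitely many $n$.
\end{itemize}

Define $\pi_n$ radially around each $c\in M_n$, sending radius $r\leq6R_n$ to radius $\max(0,2r-6R_n)$. Let it be the identity elsewhere. This map is 2-Lipschitz and moves points by at most $3R_n$. For a point $p$ put $p_n=\pi_n\circ\cdots\circ\pi_0(p)$, and say that $n$ \emph{captures} $p$ if $p_n\in M_n$. By $(*)$, for any $p,q$ in one plane there are infinitely many $n$ with $p_n=q_n\in M_n$.

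We will choose vectors $\eta_n(c)\in[0,2^n)^2$ for $c\in M_n$, and set
\[g_n(p)=\sum_{c\in M_n}\eta_n(c)\max\big(0,1-|p-c|/R_n\big),\]
where the sum is over the plane of $p$. Given $n$ and $c\in M_n$, write $c^m=\pi_m\circ\cdots\circ\pi_{n+1}(c)$ for $m>n$. Let $n^+$ be the least $m>n$ with $c^m\in M_m$, which exists by $(*)$. We require
\begin{equation}\label{eq:eta}
\frac{c-c^{n^+}}{100}+\eta_n(c)+\sum_{n<m<n^+}g_m(c^m)\in2^n\Z^2.
\end{equation}
This determines $\eta_n(c)$ from finitely many values $\eta_m(c')$ with $n<m<n^+$ and $|c'-c|\leq5R_m$.

To see that this definition terminates, choose $N>n$ with $c$ within $2R_N$ of $M_N$. Any pair $(m,c')$ with $m<N$ reached by a chain of dependencies has $|c'-c|\leq5R_N/99$. The maps $\pi_{m+1},\dots,\pi_{N-1}$ move $c'$ by at most $3R_N/99$ in total, and $\pi_N$ then sends it into $M_N$. So $(m,c')$ depends only on levels below $N$. Thus each $\eta_n(c)$ is defined in finitely many steps, and the maps $\eta_n$ are Borel.

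When $n$ captures $p$, put
\[\theta_n(p)=\frac{p-p_n}{100}+\sum_{m<n}g_m(p_m)\in\R^2.\]
If $n<n'$ are consecutive levels capturing $p$, then (\ref{eq:eta}) for $c=p_n$ says that $\theta_{n'}(p)-\theta_n(p)\in2^n\Z^2$. If $p_n=q_n\in M_n$, then $\theta_n(q)-\theta_n(p)$ equals
\[\rho(p,q)=\frac{q-p}{100}+\sum_m\big(g_m(q_m)-g_m(p_m)\big),\]
which does not depend on $n$. The map $p\mapsto g_m(p_m)$ has Lipschitz constant at most $2^{m+1}\cdot\sqrt2\,2^m/R_m$. These constants sum to less than $10^{-4}$. By the contraction principle, $\rho(p,\cdot)$ is a bijection from the plane onto $\R^2$.

Let $\tilde L$ be the set of $p$ with $\theta_n(p)\in\Z^2$ for the levels $n$ capturing $p$. For $p\in\tilde L$ let $\theta(p)\in\Od$ be the 2-adic limit of these vectors. In the plane of any point $p$, the set $\tilde L$ is the preimage under $\rho(p,\cdot)$ of a coset of $\Z^2$. So $\rho(p,u_i(p))=e_i$ defines commuting permutations of $\tilde L$, and $\theta(u^g(p))=\theta(p)+g$. The Lipschitz bound gives $|u_i(p)-p-100e_i|<1.1$, and shows that distinct points of $\tilde L$ are more than 99 apart.

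Round each point of $\tilde L$ down to a lattice point. This changes differences by less than $\sqrt2$, so by Lemma \ref{lem:grid} the result is a grid. Finally, on the orbits where a coordinate of $\theta$ is an ordinary integer, add the 2-adic integer $1/3$ to that coordinate. This makes $\theta$ regular.
\end{proof}

\section{Solvable templates}\label{sec:yes}

Fix a $\Sigma^1_2$ set $P$, a number $e$, and the tree $T=T^e$ from (\ref{eq:normal}). A solution of our recursion will name a real $w$. The digits will supply a set of rare events. If there are infinitely many events, and they are sparse enough to bound a branch of $T_w$, the solution will have to carry out an infinite chain of polynomial evaluations.

\begin{dfn}
A finite set $\{k_0<\dots<k_{n-1}\}$ is \textbf{$w$-alive} if there is $r\in T_w$ of length $n$ with $r(i)+3i\leq k_i$ for all $i<n$.
\end{dfn}

For a subset of $\{0,\dots,k\}$ this is decidable from $w\res(k+1)$.

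Put $\ell_k=2^{\lfloor k/2\rfloor+1}$ and $C_k=\Delta_k^2$. Computably give each $\Delta_k$ the structure of a field with $4^{\ell_k}$ elements. For even $k$ we have $C_{k+1}=C_k$. For odd $k$ we have $|C_{k+1}|=|\Delta_k|^4$, and we computably identify $C_{k+1}$ with the polynomials of degree at most 3 over $\Delta_k$.

Call the string $((1,1),(0,0),\dots,(0,0))\in\Delta_k$ \textbf{special}. The set of \textbf{events} of $d\in\prod_k\Delta_k$ is
\[E(d)=\{k: k\text{ is even and }d_k\text{ is special}\}.\]

Let $V_k$ be the set of pairs $(\omega,\lambda)$, where $\omega\in2^k$ and $\lambda$ maps the subsets of $\{0,\dots,k-1\}$ to $C_k\cup\{\bot\}$. Define $f_k(d_k,(\omega',\lambda'))=(\omega'\res k,\lambda)$, where $\lambda$ is given by these rules.
\begin{enumerate}
\item[(a)] Suppose $k$ is odd. If $\lambda'(\tau)=\bot$, then $\lambda(\tau)=\bot$. If $\lambda'(\tau)$ is the polynomial $c$, then $\lambda(\tau)=(d_k,c(d_k))$.
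\item[(b)] Suppose $k$ is even and $d_k$ is not special. Then $\lambda(\tau)=\lambda'(\tau)$.
\item[(c)] Suppose $k$ is even and $d_k$ is special. If $\tau\cup\{k\}$ is $\omega'$-alive and $\lambda'(\tau\cup\{k\})\neq\bot$, then $\lambda(\tau)=\lambda'(\tau\cup\{k\})$. Otherwise $\lambda(\tau)$ is a fixed element of $C_k$.
\end{enumerate}

\begin{dfn}
Let $Y$ be the SFT which Theorem \ref{thm:simulation} gives for this recursion. We define $\s D_e$ to be the template of $Y\el$.
\end{dfn}

The map $e\mapsto\s D_e$ is computable. For $w\in2^\N$, let $G_w$ consist of those $d$ for which no infinite set differing finitely from $E(d)$ has all of its finite initial segments $w$-alive. This set is Borel and invariant under finite changes.

\begin{lem}\label{lem:tame}
The recursion has a Borel solution on $G_w$.
\end{lem}
\begin{proof}
We take $a_k(d)=(w\res k,\lambda_k)$. If there are no events $\geq k$, put $\lambda_k(\tau)=\bot$ for all $\tau$. This is consistent with (a) and (b). Otherwise the rules either give $\lambda_k(\tau)$ outright, as in (c) when $\tau\cup\{k\}$ is not alive, or express it through a single value of $\lambda_{k+1}$. Following these references visits the values
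\[\lambda_m\big(\tau\cup(E(d)\cap[k,m))\big),\qquad m\geq k.\]
If this never stopped, then $\tau\cup(E(d)\cap[k,\infty))$ would be infinite with all initial segments alive. That is impossible for $d\in G_w$. So $\lambda_k$ is well defined, and it is a Borel function of $(d_j)_{j\geq k}$.
\end{proof}

\begin{thm}\label{thm:yes}
If $e\in P$, then $\s D_e$ is Borel solvable. For every $e$, it is measurably solvable and Baire solvable.
\end{thm}
\begin{proof}
Let $X$ be a free Borel $\Z^2$-space, and take $L$ and $\theta$ from Theorem \ref{thm:grid}. Put $O_w=\{z\in\Od^*:d(z)\in G_w\}$. Lemma \ref{lem:tame} and Theorem \ref{thm:simulation} give a Borel equivariant map $\psi:O_w\to Y$.

If $e\in P$, choose $w$ so that $T_w$ has no infinite branch. By K\"onig's lemma $O_w=\Od^*$. Labeling $p\in L$ by $\psi(\theta(p))(0)$ gives a Borel solution.

For arbitrary $e$, fix any $w$. The set $G_w$ contains every $d$ with finitely many events, so $O_w$ is Haar conull by the Borel--Cantelli lemma. It also contains every $d$ whose events have upper density greater than $1/3$, because alive sets satisfy $k_i\geq3i$. So $O_w$ is comeager.

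For $c\in\Od$, let $X_c$ be the union of the orbits on which $\theta+c$ takes values in $O_w$. Using $\theta+c$ in place of $\theta$ gives a Borel solution on $X_c$. Each $x$ lies in $X_c$ for almost every $c$, and for comeager many $c$. By Fubini's theorem some $X_c$ is conull for the given measure. By the Kuratowski--Ulam theorem some $X_c$ is comeager for the given topology. Since $Y\el$ is nonempty, we can extend the solution to the remaining orbits using choice.
\end{proof}

\section{Unsolvable templates}\label{sec:no}

Suppose that $e\notin P$ and, toward a contradiction, that $\s D_e$ has a Borel solution on $\Od$. For $z\in\Od$, take the nearest grid point, breaking ties lexicographically by displacement. Let $y(z)\in Y$ be the configuration read from that point, and put $\hat z=o(y(z))$. By Lemma \ref{lem:grid}, the map $z\mapsto\hat z$ sends each orbit onto an orbit, and on each orbit
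\begin{equation}\label{eq:qi}
95|\hat z-\hat z'|-160\leq|z-z'|\leq105|\hat z-\hat z'|+160.
\end{equation}

Write
\[\hat d_k(z)=d_k(\hat z),\qquad\hat E(z)=E(d(\hat z)),\qquad a_k(y(z))=(\omega_k^z,\lambda_k^z).\]
If $\hat E(z)$ is infinite, then $\hat z$ is regular, by the choice of the special strings. Put $w(z)=\bigcup_k\omega^z_k$ if $\hat z$ is regular, and $w(z)=0^\infty$ otherwise. By Theorem \ref{thm:simulation}(1), the Borel map $w:\Od\to2^\N$ is constant on orbits.

Put $m_0=0$ and $m_k=s_k-k$ for $k\geq1$. Then $m_{k+1}\geq t_k+\ell_k+k+1$. We call the $m_k$-blocks in the domain of $z\mapsto\hat z$ the \textbf{$k$-cells}.

\begin{lem}\label{lem:cells}
There is a constant $C$ such that the following hold for all large $k$, every $(k+1)$-cell $Z$, and every $d\in\Delta_k$.
\begin{enumerate}
\item The proportion of $k$-cells in $Z$ containing a point with $\hat d_k=d$ is at most $C4^{-\ell_k}$.
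\item Some $k$-cell in $Z$ has $\hat d_k=d$ at all of its points.
\item On any $k$-cell, the pair $(\lambda_k^z,\hat d_k(z))$ takes at most four values.
\end{enumerate}
\end{lem}
\begin{proof}
All of the diameter estimates come from (\ref{eq:qi}). The points with $d_k=d$ form one $t_k$-block in each $(t_k+\ell_k)$-block. The image of $Z$ has diameter $O(2^{m_{k+1}})$, so it meets $O(4^{m_{k+1}-t_k-\ell_k})$ of these $t_k$-blocks. The preimage in $Z$ of each has diameter $O(2^{t_k})$, so it meets $O(4^{t_k-m_k})$ of the $4^{m_{k+1}-m_k}$ $k$-cells in $Z$. This proves (1).

For (2), let $z_0$ be a central point of $Z$. In the $(t_k+\ell_k)$-block of $\hat z_0$, let $B$ be the $t_k$-block with $d_k=d$. Take $z_1$ in the orbit of $z_0$ with $\hat z_1$ central in $B$. Then $|z_1-z_0|=O(2^{t_k+\ell_k})$, so $z_1\in Z$ for large $k$. The image of the $k$-cell of $z_1$ has diameter $O(2^{m_k})$ and $m_k\leq t_k-k$, so this image lies in $B$ for large $k$.

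For (3), the image of a $k$-cell has diameter less than $2^{s_k}$ for large $k$. So it meets at most four $s_k$-blocks, and Theorem \ref{thm:simulation}(1) applies.
\end{proof}

A random point has too few events for our purposes, and a generic point has too many. We combine the two. Let $z[k]$ be the string of digits of $z$ in positions $[m_k,m_{k+1})$, and let $K_k$ be the finite set of such strings. Let $b=(b_k)_k$ be uniformly random in $\prod_kK_k$.

Let $H_k$ be the space of measurable $K_k$-valued functions of $(b_j)_{j>k}$, modulo null sets. It is Polish under the metric $\Pr(h_k\neq h_k')$. For $h\in H=\prod_kH_k$ and an infinite set $A$ of even numbers, define a random point $z=z_{A,h}(b)$ by
\[z[k]=\begin{cases}h_k((b_j)_{j>k})&\text{if }k\in A,\\ b_k&\text{if }k\notin A.\end{cases}\]
The $(k+1)$-cell of $z$ is a function of $(b_j)_{j>k}$. If $k\notin A$, then given these variables the $k$-cell of $z$ is uniformly distributed inside that cell.

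\begin{lem}\label{lem:sample}
There are $A$, $h$ and $w^*\in2^\N$ such that every finite subset of $A$ is $w^*$-alive and, almost surely, $z=z_{A,h}(b)$ satisfies
\[w(z)=w^*,\qquad\hat E(z)\subseteq^*A,\qquad\hat E(z)\text{ is infinite.}\]
\end{lem}
\begin{proof}
Changing finitely many coordinates of $b$, $h$ or $A$ changes only finitely many digits of $z$, and so does not change $w(z)$. By Kolmogorov's zero-one law, $w(z)$ has an almost sure value $w(A,h)$. This is Borel in $(A,h)$, since the law of $z$ depends continuously on $(A,h)$. By the topological zero-one law, $w(A,h)$ takes a single value $w(A)$ for comeager many $h$. The map $A\mapsto w(A)$ is Borel and invariant under finite changes. By Lemma \ref{lem:ramsey}, it has a constant value $w^*$ on $[B]^\N$ for some infinite set $B$ of even numbers.

Since $e\notin P$, the tree $T_{w^*}$ has an infinite branch $r$. Choose $A\in[B]^\N$ whose $i$th element is at least $r(i)+3i$ for every $i$. Every finite subset of $A$ is then $w^*$-alive. For any $h$ and all large $k\notin A$, Lemma \ref{lem:cells}(1) gives $\Pr(k\in\hat E(z))\leq C4^{-\ell_k}$. So $\hat E(z)\subseteq^*A$ almost surely.

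It remains to show that $\hat E(z)$ is almost surely infinite for comeager many $h$. If not, then for some $n$ and $\varepsilon>0$ the Borel set
\[N=\{h:\Pr(\hat E(z)\subseteq[0,n))>\varepsilon\}\]
is comeager in a nonempty basic open subset of $H$. Choose a large $k\in A$ with $k\geq n$ on which this open set places no restriction. By the Kuratowski--Ulam theorem, we can fix $(h_j)_{j\neq k}$ so that the corresponding section of $N$ is comeager in $H_k$.

Lemma \ref{lem:cells}(2) gives a function $h_k^*\in H_k$ which selects, in the $(k+1)$-cell of $z$, a $k$-cell on which $\hat d_k$ is always special. Every $h_k$ within distance $\varepsilon$ of $h_k^*$ gives $\Pr(k\in\hat E(z))\geq1-\varepsilon$. So the section of $N$ misses a ball, a contradiction.
\end{proof}

\begin{thm}\label{thm:no}
If $e\notin P$, then $\s D_e$ has no Borel solution on $\Od$.
\end{thm}
\begin{proof}
Continue with the supposed solution, and fix $A$, $h$ and $w^*$ from Lemma \ref{lem:sample}. Given $n$, call $b$ \emph{good} if $z=z_{A,h}(b)$ has $w(z)=w^*$ and $\hat E(z)\cap[n,\infty)$ is an infinite subset of $A$. Choose $n$ so large that Lemma \ref{lem:cells} applies for all $k\geq n$, that $b$ is good with probability greater than $0.9$, and that
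\begin{equation}\label{eq:sum}
\sum_{k\geq n}3C\,4^{k+3-\ell_k}<0.1.
\end{equation}
For $k\geq n$ put $c_k(b)=\lambda_k^z\big(\hat E(z)\cap[n,k)\big)$.

Suppose $b$ is good. Then $\hat z$ is regular, so rules (a)--(c) hold along $\hat z$. Rule (c) gives $c_k\neq\bot$ at every event $k\geq n$. Rules (a) and (b) carry this down to every $k\geq n$. All finite subsets of $\hat E(z)\cap[n,\infty)$ are alive, so
\begin{equation}\label{eq:chain}
c_k=c_{k+1}\ \text{ for even }k,\qquad c_k=\big(\hat d_k(z),c_{k+1}(\hat d_k(z))\big)\ \text{ for odd }k.
\end{equation}

Let $m>n$ be odd. Form $b'$ from $b$ by resampling the coordinates $\geq m$ independently, and write $z'$ and $c_k'$ for the resulting values. Since $c_n$ is measurable and takes finitely many values, it can be approximated in probability by functions of finitely many coordinates. Hence
\begin{equation}\label{eq:close}
\Pr(c_n=c_n')\to1\quad\text{as }m\to\infty.
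\end{equation}

On the other hand, suppose that $b$ and $b'$ are both good and $c_n=c_n'$. By (\ref{eq:chain}), one of the following occurs:
\begin{enumerate}
\item[(i)] $c_m=c_m'$, and so $\hat d_m(z)=\hat d_m(z')$;
\item[(ii)] for some odd $k\in[n,m)$, the polynomials $c_{k+1}$ and $c_{k+1}'$ are distinct but agree at $\hat d_k(z)$.
\end{enumerate}

For (i), condition on $(b_j)_{j>m}$ and $(b_j')_{j\geq m}$. This fixes the $m$-cell of $z'$, and by Lemma \ref{lem:cells}(3) it leaves at most four possibilities for $\hat d_m(z')$. The coordinate $b_m$ is still uniform and $m\notin A$. So (i) has probability at most $4C4^{-\ell_m}$, by Lemma \ref{lem:cells}(1).

For (ii), fix $k$ and condition on $(b_j,b_j')_{j>k}$. This fixes the $(k+1)$-cells of $z$ and $z'$. There are at most four possibilities for $\lambda_{k+1}^z$, and each has $2^{k+1}$ arguments. So $c_{k+1}$ lies in a known set of size at most $2^{k+3}$, and so does $c_{k+1}'$. Distinct polynomials of degree at most 3 agree at no more than three points. Thus (ii) for this $k$ forces $\hat d_k(z)$ into a known set of size at most $3\cdot4^{k+3}$. Again $b_k$ is still uniform and $k\notin A$, so this has probability at most $3C4^{k+3-\ell_k}$.

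By (\ref{eq:sum}), we get $\Pr(c_n=c_n')\leq0.2+0.1$ for every odd $m>n$. This contradicts (\ref{eq:close}).
\end{proof}

\begin{thm}\label{thm:complete}
For every $n\geq2$, the set $\DOM(n)$ is $\Sigma^1_2$-complete.
\end{thm}
\begin{proof}
By Theorem \ref{thm:std}, a template is Borel solvable if and only if some real codes a Borel solution on $F(2^{\Z^n})$. Being such a code is $\Pi^1_1$, so $\DOM(n)$ is $\Sigma^1_2$. For $n=2$, hardness follows from Theorems \ref{thm:yes} and \ref{thm:no}.

For $n>2$, expand $\s D_e$ by relations $R_3,\dots,R_n$ which always hold. A solution on a $\Z^n$-space is then just a solution for the action of $\Z^2\leq\Z^n$. So Theorem \ref{thm:yes} carries over, and for $e\notin P$ there is no Borel solution on $\Od\times\Z^{n-2}$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:separation} and \ref{cor:effective}]
For the first, take $\s D_e$ with $e\notin P$, expanded as above. For the second, the templates with a $\Delta^1_1(r)$ solution on $F(2^{\Z^n})$ form a $\Pi^1_1(r)$ subset of $\DOM(n)$; see \cite[4D.3]{Moschovakis}. When $r$ is $\Delta^1_2$, this subset is $\Pi^1_2$. By Theorem \ref{thm:complete} it cannot be all of $\DOM(n)$.
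\end{proof}

\appendix
\section{The basic tiles}\label{app}

Here we prove Lemma \ref{lem:base}. The induction follows Robinson's argument \cite{Robinson}.

A letter consists of a number $\delta\in\{-2,\dots,2\}$, bits $\alpha$ and $\beta$, and two parity marks. We impose the following rules on rows, read from left to right. We impose the same rules on columns, read upward, with rows and columns exchanged and $(\delta,\alpha)$ replaced by $(-\delta,\beta)$.
\begin{enumerate}
\item[(R1)] The bit $\alpha$ depends only on the column.
\item[(R2)] Columns are marked alternately odd and even. On an odd row, $\delta=0$ in the odd columns and $\delta>0$ in the even columns.
\item[(R3)] If the sites of a row with $\delta<0$ are skipped, successive sites follow the cyclic pattern
\[(\delta=0,\alpha=0),\quad\delta=1,\quad(\delta=0,\alpha=1),\quad\delta=2.\]
\item[(R4)] If the sites of a row with $\delta=-2$ are skipped, a site with $\delta=-1$ and $\alpha=0$ can be followed only by a site with $\delta=0$.
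\end{enumerate}
Rules (R3) and (R4) become local when each site also records the data of the last unskipped site in its row and in its column.

On a regular orbit, the functions $\delta,\alpha,\beta$ of Section \ref{sec:local} and the true parities satisfy these rules. For a row with $v(\zeta)=j$, this follows by listing the multiples of $2^j$ modulo $2^{j+2}$ for (R3), and, when $j\geq1$, the multiples of $2^{j-1}$ modulo $2^{j+1}$ for (R4). Unskipped sites occur periodically, so the records are determined. This defines $\sigma$.

Now take any configuration. We construct sets of columns $\Z=S_0\supset S_1\supset\cdots$, where $S_i$ is a coset of $2^i\Z$, and similar sets of rows. A column in $S_i\setminus S_{i+1}$ has \emph{rank} $i$, and likewise for rows. The inductive hypothesis at $j$ is that the sets are defined up to index $j+1$, and that:
\begin{itemize}
\item if the row or the column of a site has rank at most $j$, then $\delta$ has the sign of the column rank minus the row rank;
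\item if one of them has rank less than $j$, then $\delta$ is this difference truncated to $[-2,2]$.
\end{itemize}
Here lines not yet ranked count as having rank greater than $j$. For $j=0$ this is (R2).

Assume the hypothesis at $j$. On a row of rank $j$, the sites with $\delta\geq0$ are those in $S_j$, and $\delta=0$ exactly at the columns of rank $j$. By (R3), $\alpha$ alternates along the columns of rank $j$, and $\delta$ alternates between 1 and 2 along $S_{j+1}$, with the value 1 following $\alpha=0$. By (R1), the pattern is the same on all rows of rank $j$. Let $S_{j+2}$ consist of the columns where it has $\delta=2$, and treat rows symmetrically. This gives the second clause at $j+1$.

Now take a row of rank $j+1$. It has $\delta=-2$ at columns of rank less than $j$, and $\delta=-1$ at columns of rank $j$. Each column of rank $j+1$ is the only member of $S_{j+1}$ between a rank $j$ column with $\alpha=0$ and the next rank $j$ column. So (R4) forces $\delta=0$ there. By (R3), there is a site with $\delta>0$ between any two consecutive columns of rank $j+1$. The only candidate is the column of $S_{j+2}$ between them. The symmetric argument for columns completes the first clause at $j+1$.

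Let $\xi$ be the 2-adic integer with $S_i=\{n:\xi+n\equiv0\pmod{2^i}\}$ for all $i$. Define $\zeta$ from the rows in the same way, and put $o(y)=(\xi,\zeta)$. This map is continuous and equivariant, and $o\circ\sigma$ is the identity. If $o(y)$ is regular, column $n$ has rank $v(\xi+n)$, and similarly for rows. So the parity marks and $\delta$ are correct. A column of rank $j$ has $\alpha=0$ exactly when the column $2^j$ to its right has rank $j+1$, that is, when digit $j+1$ of its coordinate is 0. So $\alpha$ is correct, and by symmetry so is $\beta$. \qed

\end{document}
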